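# Hardness of hypercontractive matrix norms from a Gaussian Motzkin–Straus theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1<p\le 2\le q<\infty$ with $p<q$. We show that, under the Exponential Time Hypothesis (ETH), no polynomial-time algorithm approximates the $p\to q$ norm of an $N\times N$ matrix within $N^{1/(\log\log N)^c}$. Under Gap-ETH, no factor $N^{o(1)}$ is achievable. The best previous bound, for the $2\to4$ norm, was about $2^{\sqrt{\log N}}$. We also complete the complexity classification of matrix norms: computing the $p\to q$ norm is NP-hard unless $p=1$, $q=\infty$ or $p=q=2$. The main tool is an exact formula, in terms of the clique number, for a hypercontractive norm of Gaussian polynomials supported on the cliques of a graph.

## 1. Introduction

For a real matrix $A$, let $\|A\|_{p\to q}=\max_{x\ne0}\|Ax\|_q/\|x\|_p$. The exponents are fixed, and are rational or infinite. We write $p'$ for the conjugate exponent and $N$ for the larger dimension of $A$. We call $(p,q)$ *central* if
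$$1<p\le2\le q<\infty\quad\text{and}\quad p<q.$$
The central range contains the $2\to4$ norm, which is closely tied to small-set expansion, tensor norms and quantum separability [1].

### Previous results

The norm is easy to compute when $p=1$, $q=\infty$ or $p=q=2$. Computing it is NP-hard when $p>q$ (Steinberg [16]) and when $p=q\notin\{1,2,\infty\}$ (Hendrickx and Olshevsky [9]). Bhattiprolu, Ghosh, Guruswami, Lee and Tulsiani [2] proved strong inapproximability for $1<p<q<2$ and $2<p<q<\infty$, using randomized reductions. Their method does not reach the central range.

In the central range, the best results are those of Barak, Brandão, Harrow, Kelner, Steurer and Zhou [1], building on Harrow and Montanaro [8]:

- The $2\to4$ norm is NP-hard to compute to inverse-polynomial precision.
- Under ETH, it cannot be approximated within $\exp(\log^{1/2-\varepsilon}N)$ in polynomial time. A constant factor requires time $N^{\log^{1-\varepsilon}N}$.
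- For even $q\ge4$, the $2\to q$ norm is hard under the Small-Set Expansion Hypothesis.

These results transfer to the pairs obtained by passing to $A^{\mathsf T}$ or $AA^{\mathsf T}$. For a general central pair, I know of no earlier hardness result, even for exact computation.

Hopkins and Tiegel [10] recently gave a polynomial-time $N^{1/8}$-approximation for the $2\to4$ norm, and they cite $2^{\sqrt{\log N}}$ as the known hardness. They ask whether an $N^\varepsilon$-approximation is possible in polynomial time for every $\varepsilon>0$. They also observe that the sum-of-squares hierarchy needs $\tilde\Omega(1/\varepsilon)$ rounds for this.

### New results

We use the following standard hypotheses.

- **ETH** [11]: 3SAT with $s$ clauses has no deterministic $2^{o(s)}$-time algorithm. *Randomized ETH* also excludes bounded-error algorithms.
- **Gap-ETH** [6, 14]: for some $\gamma,\lambda>0$, no deterministic $O(2^{\lambda k})$-time algorithm distinguishes satisfiable 3CNF formulas with $k$ clauses from those in which at most $(1-\gamma)k$ clauses can be satisfied.

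**Theorem 1.** Let $(p,q)$ be central. There are constants $c,c'>0$ such that the following hold for approximating $\|A\|_{p\to q}$.

(a) Under ETH, no polynomial-time algorithm achieves the factor $N^{1/(\log\log N)^c}$.

(b) Under Gap-ETH, for every sufficiently small $\varepsilon>0$, no algorithm achieves the factor $N^\varepsilon$ in time $O\big(N^{c'/(\varepsilon\log^4(1/\varepsilon))}\big)$. In particular, no polynomial-time algorithm achieves a factor $N^{o(1)}$.

(c) Under randomized ETH, no algorithm achieves any constant factor in time $N^{\log N/(\log\log N)^c}$.

**Theorem 2.** Let $1\le p,q\le\infty$. Unless $p=1$, $q=\infty$ or $p=q=2$, approximating $\|A\|_{p\to q}$ within $1+N^{-\varepsilon}$ is NP-hard under deterministic reductions, for every fixed $\varepsilon>0$.

Theorem 2 settles the classification of matrix $p\to q$ norms. Theorem 1 extends to tensor spectral norms and to optimization over separable states (Corollary 9).

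Part (b) answers the question of [10] negatively if the degree of the polynomial running time may not depend on $\varepsilon$. We do not exclude time $N^{f(\varepsilon)}$ for arbitrary $f$. Nor do we prove NP-hardness of constant-factor approximation in the central range.

### The idea

Bruno and Vaccaro [3] prove that the information bottleneck and the privacy funnel are NP-hard by bounding non-polynomial functionals sharply in terms of the clique number. For the privacy funnel, they show that the functional is convex when mass is moved between two incompatible symbols. One of the two symbols can then be eliminated, and repeating this leaves an optimizer supported on a clique. The argument descends from Motzkin and Straus [15].

We apply this argument to the $L_r$ norm of a polynomial in complex Gaussians, moving mass between two non-adjacent *variables*. The resulting norm is exactly $\Lambda^{\omega(G)}$, where $\omega(G)$ is the clique number. Because it is exponential in $\omega(G)$, no separate gap amplification is needed.

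We then choose parameters so that $\log\Lambda\approx\delta^2$, while an optimizer essentially has degree $\delta\,\omega(G)$. On an $n$-vertex graph, truncating the degree gives size $\exp(\tilde O(\delta)n)$ and gap $\exp(\Omega(\delta^2n))$. Manurangsi [13] obtained a similar trade-off for Densest $k$-Subgraph by a different argument.

### Conventions

We write $|x|$ for the Euclidean norm and $\|\cdot\|_r$ for both $\ell_r$ and $L_r$ norms. Implied constants may depend on the exponents. Throughout, $r\ge2$ and $m=r/2$. The letter $z$ denotes a standard complex Gaussian, with $\mathbb E|z|^2=1$, and $g$ denotes a standard real Gaussian.

Intermediate matrices have explicitly computable real entries, and only the final matrix is rounded. Since $\|E\|_{p\to q}\le\sum|E_{ij}|$, rounding to $O(\log N)$ bits gives any required inverse-polynomial accuracy.

We use the following fact twice. Let $\xi,a,b$ be real vectors with $|\xi|=1$ and $|a|,|b|\le1$, and suppose $\langle a,\xi\rangle,\langle b,\xi\rangle\ge1-\tau\ge0$. Then
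$$|a-\xi|^2\le2\tau,\qquad \langle a,b\rangle\ge1-4\tau. \tag{1}$$
The first inequality is immediate. The second follows from $2\langle a,b\rangle\ge|a+b|^2-2\ge4(1-\tau)^2-2$.

## 2. A Gaussian Motzkin–Straus theorem

Let $G=(V,E)$ be a graph, and let $\mathcal K$ be the family of its cliques, including the empty set. Let $(z_u)_{u\in V}$ be independent standard complex Gaussians. For $\rho>0$ and $x\in\mathbb C^{\mathcal K}$, define
$$T_\rho x=\sum_{K\in\mathcal K}x_K\,\rho^{|K|}\prod_{u\in K}z_u,\qquad \Lambda_r(\rho)=\max_{|a|^2+|b|^2=1}\|a+\rho bz\|_r\ \ge 1.$$

**Theorem 3.** For every real $r\ge2$,
$$\max_{|x|=1}\|T_\rho x\|_r=\Lambda_r(\rho)^{\omega(G)}.$$

The proof rests on a convexity property.

**Lemma 4.** For each $a\in\mathbb C$, the function $\psi(a,t)=\mathbb E|a+\sqrt t\,z|^r$ is convex in $t\ge0$.

*Proof.* Let $\mathcal D=\frac14\Delta$ on $\mathbb C=\mathbb R^2$. On functions of $s=|w|^2$, it acts as $\partial_s\,s\,\partial_s$. Fix $\epsilon>0$, and put $F(w)=\phi(s)=(\epsilon+s)^m$. The heat equation gives
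$$\partial_t^2\,\mathbb EF(a+\sqrt t z)=\mathbb E(\mathcal D^2F)(a+\sqrt tz).$$
With $\theta=s/(\epsilon+s)\in[0,1)$, we have
$$\begin{aligned}\mathcal D^2F&=2\phi''+4s\phi'''+s^2\phi''''\\&=m(m-1)(\epsilon+s)^{m-2}\big[2(1-\theta)^2+(m-1)\theta(4-3\theta)+(m-1)^2\theta^2\big]\ \ge0.\end{aligned}$$
So $\mathbb EF(a+\sqrt tz)$ is convex in $t$. Now let $\epsilon\to0$. ∎

*Proof of Theorem 3.* Call a vertex *active* in $x$ if it lies in some $K$ with $x_K\ne0$. Choose a maximizer $x$ with as few active vertices as possible.

Suppose that two active vertices $u,v$ are not adjacent. No clique contains both, so we can split $x=x^0+x^u+x^v$ according to whether a clique contains neither, contains $u$, or contains $v$. Correspondingly,
$$T_\rho x=f_0+z_uf_u+z_vf_v,$$
where $f_0,f_u,f_v$ involve neither $z_u$ nor $z_v$.

For $\alpha,\beta\ge0$, put $x(\alpha,\beta)=x^0+\sqrt\alpha\,x^u+\sqrt\beta\,x^v$. Integrating over $z_u$ and $z_v$ first gives
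$$\|T_\rho x(\alpha,\beta)\|_r^r=\mathbb E\,\psi\big(f_0,\ \alpha|f_u|^2+\beta|f_v|^2\big).$$
By Lemma 4, this is convex in $(\alpha,\beta)$. The condition $|x(\alpha,\beta)|=1$ defines a line segment through $(1,1)$, so one of its endpoints is also a maximizer. At that endpoint $u$ or $v$ is inactive, and no new vertex is active. This contradicts the choice of $x$. Hence the active vertices form a clique.

It remains to treat a complete graph on $k\le\omega(G)$ vertices, which is the standard tensorization argument. Write $\Lambda=\Lambda_r(\rho)$. If $f_0,f_1$ do not involve $z_u$, then
$$\|f_0+\rho z_uf_1\|_r^2\le\Lambda^2\big\||f_0|^2+|f_1|^2\big\|_{r/2}\le\Lambda^2\big(\|f_0\|_r^2+\|f_1\|_r^2\big).$$
Induction gives $\|T_\rho x\|_r\le\Lambda^k|x|\le\Lambda^{\omega(G)}|x|$. Equality holds for the product $\prod_u(a+\rho bz_u)$ over a maximum clique, with $(a,b)$ optimal. ∎

## 3. One variable, just past the critical point

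Janson's inequality [12] gives $\Lambda_r(\rho)=1$ for $\rho^2\le1/m$. We work slightly above this threshold. For small $\delta>0$, put
$$\rho_r^2=\frac1m\Big(1+\frac{m-1}{m}\,\delta\Big),\qquad \xi=\frac{(1,\sqrt\delta)}{\sqrt{1+\delta}},\qquad \Lambda_r=\Lambda_r(\rho_r).$$
The parameters are chosen so that the same vector $\xi=(\xi_0,\xi_1)$ is nearly optimal for every $r$.

**Lemma 5.** Both $\log\Lambda_r$ and $\log\|\xi_0+\rho_r\xi_1z\|_r$ equal $\frac{r-2}{4r}\delta^2+O(\delta^3)$.

*Proof.* For $r=2$ both quantities vanish. Assume $m>1$, and put $\Psi(t)=\psi(1,t)$ and $\Phi(t)=(1+mt)^m$.

*Step 1: $\Psi/\Phi<1$ on $(0,\infty]$.* This is a strict case of Janson's inequality (compare Carlen [4]), and we prove it directly.

At infinity the ratio tends to $\Gamma(m+1)/m^m$, which is less than $1$. For $1<m\le2$ this follows from $\Gamma(m)\le1$, and for larger $m$ by induction.

For $s=|a|^2>0$ we have $\psi(a,t)=s^m\Psi(t/s)$. The heat equation $\partial_t\psi=\partial_s s\partial_s\psi$ therefore becomes $\mathcal L\Psi=0$ on $t>0$, where
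$$\mathcal Lf=t^2f''-(1+(2m-1)t)f'+m^2f.$$
Direct calculation gives
$$\mathcal L\Phi=-m^2(m-1)\,t\,(1+mt)^{m-2}<0.$$

The ratio $\Psi/\Phi$ equals $1$ at $0$. If it were at least $1$ somewhere in $(0,\infty)$, it would attain its maximum $\lambda\ge1$ at an interior point. There $f=\lambda\Phi-\Psi$ satisfies $f=f'=0$ and $f''\ge0$, so $\mathcal Lf\ge0$. This contradicts $\mathcal Lf=\lambda\mathcal L\Phi<0$.

*Step 2: expansion near zero.* Put $w=\sqrt t z$, and expand $(1+w)^m(1+\bar w)^m$ on the event $|w|\le1/2$. The complementary event contributes $O(t^3)$. Rotation invariance and $\mathbb E|z|^4=2$ give
$$\Psi(t)=1+m^2t+\tfrac12m^2(m-1)^2t^2+O(t^3).$$
For a unit vector $(a,b)$ with $y=|b/a|^2\in[0,\infty]$, let $L_\delta(y)=r\log\|a+\rho_rbz\|_r$. For $y\le1$,
$$\begin{aligned}L_\delta(y)&=\log\Psi(\rho_r^2y)-m\log(1+y)\\&=(m-1)\big(\delta y-\tfrac12y^2\big)+O(\delta y^2+y^3).\end{aligned} \tag{2}$$

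*Step 3: the maximum.* By (2), there is a constant $y_0>0$ such that $L_\delta(y)\le(m-1)(\delta y-y^2/4)$ whenever $\delta,y\le y_0$. Thus $L_\delta\le0$ on $[4\delta,y_0]$.

By Step 1, $L_0<0$ on the compact set $[y_0,\infty]$. By joint continuity, $L_\delta<0$ there for small $\delta$.

On $[0,4\delta]$, (2) gives $L_\delta\le(m-1)\delta^2/2+O(\delta^3)$, with equality up to $O(\delta^3)$ at $y=\delta$. Dividing by $r$ proves the lemma. ∎

## 4. Discretization

**Lemma 6.** Let $X$ have density proportional to $h(x)e^{-x^2/2}$, where $h$ is a fixed positive polynomial with rational coefficients. Split $\mathbb R$ into $Q$ intervals of probability $1/Q$. In time $Q^{O(1)}$ one can choose a rational point of magnitude $O(\sqrt{\log Q})$ in each interval. If $\tilde X$ is the point chosen in the interval containing $X$, then
$$\|X-\tilde X\|_r=O\big(Q^{-1/r}\sqrt{\log Q}\big).$$

*Proof.* Choose $L=O(\sqrt{\log Q})$ such that $\mathbb E[(1+|X|^r)\mathbf 1_{|X|>L}]\le1/(2Q)$. Each interval has mass at least $1/(2Q)$ inside $[-L,L]$, and bisection finds a point there. The parts of the intervals inside $[-L,L]$ have total length $2L$, so they contribute at most $(2L)^r/Q$ to $\mathbb E|X-\tilde X|^r$. The event $|X|>L$ contributes at most $2^r/Q$. ∎

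Let $B$ be a large integer, and put
$$j=\lceil2\log_2B\rceil,\qquad \epsilon=B^{-2}.$$
Call a quantity *moderate* if it is at most $\exp(O(\log^2B))$. Let $\mathcal P$ be the space of complex multilinear polynomials of degree at most $j$ in $B$ variables. Its dimension $D\le(B+1)^j$ is moderate.

**Lemma 7.** There is a list $\Omega_r$ of moderately many points of $\mathbb C^B$ such that, for all $f\in\mathcal P$,
$$e^{-\epsilon}\|f(z_1,\dots,z_B)\|_r\le\big(\mathbb E_{\zeta\in\Omega_r}|f(\zeta)|^r\big)^{1/r}\le e^{\epsilon}\|f(z_1,\dots,z_B)\|_r.$$
The list can be found deterministically in time $\exp\exp(O(\log^2B))$, or with probability $0.99$ in moderate time.

*Proof.* Normalize the coefficient vector of $f$ to have length $1$. Then $\|f(z)\|_r\ge\|f(z)\|_2=1$, and the coefficients have $\ell_1$ norm at most $\sqrt D$.

Apply Lemma 6 to the real and imaginary parts of each $\sqrt2z_u$, obtaining independent variables $\tilde z_u$. Telescoping each monomial and using independence gives, for a constant $C$,
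$$\|f(z)-f(\tilde z)\|_r\le\sqrt D\,j\,C^j\,\|z_1-\tilde z_1\|_r.$$
For a moderate $Q$ this is at most $\epsilon/10$. Moreover $|f(\tilde z)|\le H$ always, where $H=\sqrt D\cdot O(\log B)^j$ is moderate.

Take an $\epsilon/(10H)$-net of the unit sphere of $\mathbb C^D$. The logarithm of its size is moderate. Let $\Omega_r$ consist of $R$ independent samples of $\tilde z$. By Hoeffding's inequality, at a fixed net point the empirical and true $r$-th moments differ by more than $(\epsilon/10)^r$ with probability at most
$$2\exp\big(-2R(\epsilon/10H)^{2r}\big).$$
So for a moderate $R$, with probability $0.99$ the two $L_r$ norms differ by at most $\epsilon/10$ on the whole net.

Both norms are $H$-Lipschitz in the coefficients. Hence any list with error at most $\epsilon/5$ on the net approximates $\|f(z)\|_r$ within $\epsilon/2$ for every unit $f$, which suffices.

For the deterministic algorithm, enumerate all $Q^{2BR}$ lists and test each on the net. The margin between $\epsilon/10$ and $\epsilon/5$ allows the test to use finite precision. ∎

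## 5. Proof of Theorem 1

**Proposition 8.** Let $(p,q)$ be central, and put $\kappa=\frac1{32}\big(\frac1p-\frac1q\big)$. Let $G$ have $n$ vertices, and let $B_0\le B\le n$, where $B_0$ is a constant. One can construct an $N\times N$ rational matrix $A$ with
$$\log N=\Theta\Big(\frac{n\log^2B}{B}\Big),\qquad \log\|A\|_{p\to q}=\frac{\kappa\,\omega(G)}{B^2}+O\Big(\frac n{B^3}+1\Big).$$
The construction takes deterministic time $N^{O(1)}+\exp\exp(O(\log^2B))$. A randomized version takes time $N^{O(1)}$ and succeeds with probability $0.98$. All constants are independent of $B$.

*Proof.* **Construction.** Put $\delta=1/(4B)$ and $\omega=\omega(G)$. Partition $V$ into $\ell=\lceil n/B\rceil$ blocks $V_1,\dots,V_\ell$ of size at most $B$. Let $\mathcal F$ be the family of cliques with at most $j$ vertices in each block. Then $|\mathcal F|\le D^\ell$.

For $r\in\{q,p'\}$, define a real matrix $M_r$ with columns indexed by $\mathcal F$. The vector $M_rx$ lists the real and imaginary parts of the polynomial $T_{\rho_r}x$ at all points of $\Omega_r^\ell$, scaled by $|\Omega_r|^{-\ell/r}$.

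If the variables outside one block are fixed, $T_{\rho_r}x$ belongs to $\mathcal P$. We can therefore apply Lemma 7 to one block at a time. Separating real and imaginary parts changes the norm by a factor of at most $\sqrt2$. Thus, for all $x\in\mathbb R^{\mathcal F}$,
$$\lambda^{-1}\|T_{\rho_r}x\|_r\le\|M_rx\|_r\le\lambda\|T_{\rho_r}x\|_r,\qquad \lambda=\sqrt2\,e^{\ell\epsilon}=e^{O(n/B^3+1)}. \tag{3}$$

Set $A=M_qM_{p'}^{\mathsf T}$. (Factoring through $\ell_2$ is also used in [2].) Its dimensions are at most $\exp(O(\ell\log^2B))$, and we pad with zeros to obtain the stated $N$. The running times follow from Lemma 7.

**Upper bound.** By duality, (3) and Theorem 3,
$$\|A\|_{p\to q}\le\|M_q\|_{2\to q}\|M_{p'}\|_{2\to p'}\le\lambda^2(\Lambda_q\Lambda_{p'})^\omega. \tag{4}$$
By Lemma 5,
$$\log(\Lambda_q\Lambda_{p'})=\tfrac12\big(\tfrac1p-\tfrac1q\big)\delta^2+O(\delta^3)=\kappa B^{-2}+O(B^{-3}). \tag{5}$$

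**Lower bound.** For $r\in\{q,p'\}$, put
$$F_r=\xi_0+\rho_r\xi_1z,\qquad w_r=\frac{|F_r|^{r-2}\overline{F_r}}{\|F_r\|_r^{r-1}},\qquad \eta_r=(a_r,b_r)=\big(\mathbb E w_r,\ \rho_r\mathbb E[zw_r]\big).$$
Then $\|w_r\|_{r'}=1$, and $\eta_r$ is real by the symmetry $z\mapsto\bar z$. Hölder's inequality gives $|\eta_r|\le\Lambda_r$. By Lemma 5,
$$\langle\eta_r,\xi\rangle=\|F_r\|_r=\Lambda_r(1-O(\delta^3)).$$
Applying (1) to the vectors $\eta_r/\Lambda_r$, we obtain
$$\eta_r=\xi+O(\delta^{3/2}),\qquad \beta:=\langle\eta_q,\eta_{p'}\rangle\ge\Lambda_q\Lambda_{p'}(1-O(\delta^3)). \tag{6}$$
In particular, $\pi:=b_qb_{p'}/\beta$ lies in $(0,2\delta)$ when $B_0$ is large.

Fix a maximum clique $K^*$. Define $h_r\in\mathbb R^{\mathcal F}$ by $h_r(K)=a_r^{\omega-|K|}b_r^{|K|}$ if $K\subseteq K^*$, and $h_r(K)=0$ otherwise. By independence, Hölder's inequality and (3),
$$|\langle h_r,x\rangle|=\Big|\mathbb E\Big[(T_{\rho_r}x)\prod_{u\in K^*}w_r(z_u)\Big]\Big|\le\|T_{\rho_r}x\|_r\le\lambda\|M_rx\|_r.$$
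By the Hahn–Banach theorem, $h_r=M_r^{\mathsf T}v_r$ for some $v_r$ with $\|v_r\|_{r'}\le\lambda$. Therefore
$$\lambda^2\|A\|_{p\to q}\ge\langle v_q,Av_{p'}\rangle=\langle h_q,h_{p'}\rangle=\beta^\omega\prod_{i=1}^{\ell}\Pr\big[\mathrm{Bin}(|K^*\cap V_i|,\pi)\le j\big].$$
Each binomial variable exceeds $j$ with probability at most $(B\pi)^{j+1}\le2^{-j}\le B^{-2}$. Hence
$$\|A\|_{p\to q}\ge\lambda^{-2}\beta^\omega(1-B^{-2})^\ell.$$
Together with (4), (5) and (6), this proves the estimate. The norm lies between $N^{-O(1)}$ and $N^{O(1)}$, so rounding the entries preserves the estimate. ∎

*Proof of Theorem 1.* Given a 3CNF formula with $k$ clauses, form the usual graph on its occurrences of literals. Two occurrences are adjacent if they lie in different clauses and are not complementary. The graph has $n$ vertices, with $k\le n\le3k$. Its clique number is the maximum number of simultaneously satisfiable clauses.

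Fix $\gamma>0$, and suppose that both $B$ and $n/B^2$ exceed a large constant depending on $\gamma$. By Proposition 8, the values of $\|A\|_{p\to q}$ in the cases $\omega=k$ and $\omega\le(1-\gamma)k$ are separated by computable thresholds with ratio
$$\exp\big(\Omega(n/B^2)\big)=N^{\Omega(1/(B\log^2B))}. \tag{7}$$

For (a) and (c) we use the near-linear PCP theorem of Dinur [5], which builds on Ben-Sasson and Sudan [7]. It provides constants $a,\gamma>0$ and a polynomial-time map from 3CNF formulas with $s$ clauses to 3CNF formulas with $k=O(s\log^as)$ clauses. Satisfiable formulas map to satisfiable ones. For unsatisfiable formulas, at most $(1-\gamma)k$ clauses of the image can be satisfied. By repeating all clauses equally often, we may assume $k\ge s$.

(a) Take $B=\lceil\log^{a+1}s\rceil$. Then $\log N=o(s)$ and $\log\log N\sim\log s$. The search in Lemma 7 takes time $\exp\exp(O((\log\log s)^2))=2^{o(s)}$. For large $s$, the ratio (7) exceeds $N^{1/(\log\log N)^{a+2}}$. A polynomial-time approximation within this factor would decide 3SAT in time $2^{o(s)}$.

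(b) Start from a Gap-ETH instance. For small $\varepsilon$, choose a constant $B=\Theta\big(1/(\varepsilon\log^2(1/\varepsilon))\big)$ for which (7) exceeds $N^\varepsilon$. An algorithm with running time $O(N^t)$ then decides the instance in time
$$\exp\big(O((t+1)\,k\,\varepsilon\log^4(1/\varepsilon))\big).$$
For small $c'$ and $\varepsilon$, this contradicts Gap-ETH when $t=c'/(\varepsilon\log^4(1/\varepsilon))$.

(c) Use the randomized construction with $B=\lfloor\sqrt n/\log n\rfloor$. The ratio (7) tends to infinity. Also $\log^2N=O(s\log^{a+6}s)$ and $\log\log N=\Theta(\log s)$. The running time $N^{\log N/(\log\log N)^{a+7}}$ is therefore $2^{o(s)}$. ∎

**Corollary 9.** With adjusted constants, and with $N$ denoting the dimension, Theorem 1 also holds for multiplicative approximation of:

1. the spectral norm of a real tensor of order three;
2. $h_{\rm Sep}(M)=\max_{|x|=|y|=1}\langle x\otimes y,M(x\otimes y)\rangle$ for positive semidefinite $M$;
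3. the maximum on the unit sphere of a quartic form, even one with nonnegative coefficients.

*Proof.* Let $a_i$ be the rows of $A$. By Cauchy–Schwarz (compare [1]), the tensor $\sum_i a_i\otimes a_i\otimes e_i$ has spectral norm $\|A\|_{2\to4}^2$. Likewise $h_{\rm Sep}\big(\sum_ia_ia_i^{\mathsf T}\otimes a_ia_i^{\mathsf T}\big)=\|A\|_{2\to4}^4$. Complex vectors give the same value, because $\|A(x+iy)\|_4^2\le\|Ax\|_4^2+\|Ay\|_4^2$ for real $x,y$.

For item 3, take $(p,q)=(2,4)$ and the form $x\mapsto\mathbb E|T_{\rho_4}x|^4$ on $\mathbb R^{\mathcal F}$. Its coefficients are nonnegative, since $\mathbb E z^a\bar z^b\ge0$ for all $a,b$. By (3), (4) and Theorem 3, the fourth root of its maximum lies between $\lambda^{-2}\|A\|_{2\to4}$ and $\Lambda_4^\omega$. It therefore satisfies the estimate of Proposition 8. ∎

## 6. Proof of Theorem 2

The exhaustive search in Lemma 7 is too slow for a polynomial-time reduction. We replace it with an explicit map from $\ell_2$ to $\ell_r$. The map is almost a contraction everywhere, and it is very nearly isometric close to one chosen direction.

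**Lemma 10.** Fix a rational $r\ge2$. For large $n$, the following can be constructed deterministically in time $n^{O(1)}$.

(i) For any fixed $\tau>0$, a matrix $J$ with $(1-\tau)|s|\le\|Js\|_r\le(1+\tau)|s|$ for all $s\in\mathbb R^n$.

(ii) A matrix $J_r$ such that every unit vector $x=(x_0,s)\in\mathbb R\times\mathbb R^n$ satisfies
$$1-O(|s|^{20})-n^{-20}\le\|J_rx\|_r\le1+n^{-20}.$$

*Proof.* Let $Z_1,\dots,Z_n$ be $t$-wise independent standard real Gaussians, for a large constant $t$. Put $\sigma=|s|$. Then $\langle s,Z\rangle=\sigma W$, where $W$ has the same first $t$ moments as $g$.

Every such $W$ can be coupled with $g$ so that
$$\|W-g\|_r\le\tau_t,\qquad\text{where }\tau_t\to0\text{ as }t\to\infty. \tag{8}$$
Indeed, any sequence of variables matching more and more Gaussian moments converges to $g$ in law. Their higher moments are bounded, so the quantile couplings converge in $L_r$.

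Let $g_0$ be a standard real Gaussian independent of everything else, and put $\mu=\mathbb E|g|^r$. For a positive polynomial $h$, define
$$R_W(x)=\mu^{-1}\,\mathbb E\big[h(g_0)\,|x_0g_0+\sigma W|^r\big].$$
We claim that $h$ and $t$ can be chosen, depending only on $r$, so that
$$1-O(\sigma^{20})\le R_W(x)\le1\qquad\text{for all unit }x. \tag{9}$$
If $r$ is an even integer, take $h=1$ and $t=r$, so that $R_W=1$. Assume now that $r$ is not an even integer.

*Choice of $h$.* Let $\mathrm{He}_k$ be the monic Hermite polynomials, and put $\alpha_k=\mu^{-1}\mathbb E[\mathrm{He}_k(g)|g|^r]$. Gaussian integration by parts and the identity $u\frac{d}{du}|u|^r=r|u|^r$ give $\alpha_{k+2}=(r-k)\alpha_k$. Since $\alpha_0=1$, every $\alpha_{2i}$ is a nonzero rational.

The standard Gaussian $x_0g_0+\sigma g$ has correlation $x_0$ with $g_0$. Hence
$$\mu^{-1}\mathbb E\big[\mathrm{He}_{2i}(g_0)\,|x_0g_0+\sigma g|^r\big]=\alpha_{2i}\,x_0^{2i}.$$
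For either choice of sign, there is therefore an even rational polynomial $h_0$ of degree $22$ with
$$\mu^{-1}\mathbb E\big[h_0(g_0)\,|x_0g_0+\sigma g|^r\big]=-(1-x_0^2)^{10}(2\pm x_0^2).$$
Choose the sign that makes the leading coefficient of $h_0$ positive. Then $h=1+\nu h_0$ is positive for a small rational $\nu>0$, and
$$1-3\nu\sigma^{20}\le R_g(x)\le1-\nu\sigma^{20}.$$
To prove (9), it now suffices to arrange that $|R_W-R_g|\le\nu\sigma^{20}$.

*Choice of $t$.* Let $\phi(w)=\mathbb E[h(g_0)|g_0+w|^r]$. Moving derivatives onto the weighted Gaussian density shows that $\phi$ is smooth, with $|\phi^{(22)}(w)|=O((1+|w|)^r)$. For $\sigma\le1/2$,
$$R_W(x)=\mu^{-1}|x_0|^r\,\mathbb E\,\phi(\sigma W/x_0).$$
Expand $\phi$ at $0$ through degree $21$. If $t\ge r+24$, the Taylor terms have the same expectations for $W$ and $g$. The remainders have expectation $O(\sigma^{22})$, uniformly in $t$ and $W$. So the required bound holds for $\sigma\le\sigma_0$, where $\sigma_0>0$ does not depend on $t$.

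For $\sigma>\sigma_0$, Minkowski's inequality and (8) give $|R_W^{1/r}-R_g^{1/r}|=O(\tau_t)$. A sufficiently large constant $t$ completes the proof of (9).

*A finite matrix.* Take a prime $Q>n$, and index the Gaussian intervals of Lemma 6 by $\mathbb F_Q$. Choose a uniformly random polynomial $f$ over $\mathbb F_Q$ of degree less than $t$. Given $f$, draw the $Z_u$ independently, with $Z_u$ a Gaussian conditioned on the interval $f(u)$. The $Z_u$ are then $t$-wise independent standard Gaussians, and the quantized vector $\tilde Z$ depends only on $f$.

Let $Y$ be independent of $Z$, with density proportional to $h(y)e^{-y^2/2}$, and quantize it by Lemma 6. Let the rows of $J_r$ be the $Q^{t+1}$ equally likely outcomes of $(\tilde Y,\tilde Z)$, scaled by $\big(\mathbb Eh(g)/(\mu Q^{t+1})\big)^{1/r}$. For unit $x$,
$$\big|\,\|J_rx\|_r-R_W(x)^{1/r}\big|=O\big(nQ^{-1/r}\sqrt{\log Q}\big).$$
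For a suitable $Q=n^{O(1)}$ this is at most $n^{-20}$, and (9) gives (ii).

For (i), use the same construction with $h=1$ and $x_0=0$, and apply (8). ∎

*Proof of Theorem 2.* **Central pairs.** We use the Motzkin–Straus inequality [15] in the form
$$2\sum_{uv\in E}s_u^2s_v^2\le\Big(1-\frac1\omega\Big)|s|^4,\qquad \omega=\omega(G).$$
Let $G$ have $n$ vertices, and put $\delta=n^{-3}$ and $\theta=n^{-5}$. Consider the following $L\le n^2$ quadratic forms in $x=(x_0,s)$:
$$\sqrt{1-2\delta}\;x_0^2,\qquad \sqrt{2-2\delta}\;x_0s_u\quad(u\in V),\qquad \sqrt2\,s_us_v\quad(uv\in E).$$
Their symmetric matrices $H_1,\dots,H_L$ have operator norm at most $1$.

Let $P(x)$ be the sum of the squares of these forms. For unit $x$ and $y=|s|^2$,
$$\begin{aligned}P(x)&=1-2\delta+2\delta y-y^2+2\sum_{uv\in E}s_u^2s_v^2\\&\le1-2\delta+2\delta y-y^2/\omega\\&\le 1-2\delta+\delta^2\omega=:P^*.\end{aligned}$$
Equality holds at a unit vector $x^*$ whose $s$-part is $\sqrt\delta$ times the indicator of a maximum clique. This $s$-part has length at most $1/n$.

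Put $S_{i,\pm}=(I\pm\theta H_i)^{1/2}$. For unit $x$ we have $|S_{i,\pm}x|^2=1\pm\theta\langle x,H_ix\rangle$, so Taylor expansion gives
$$\Big(\frac1{2L}\sum_{i,\pm}|S_{i,\pm}x|^r\Big)^{1/r}=1+\frac{r-2}{8L}\theta^2P(x)+O(\theta^4).$$

For $r\in\{q,p'\}$, let $M_r$ be the vertical stack of the matrices $(2L)^{-1/r}J_rS_{i,\pm}$. The upper bound in Lemma 10(ii) applies to every vector. After normalization, each $S_{i,\pm}x^*$ has an $s$-part of length $O(1/n)$, so the lower bound loses only $O(n^{-20})$ on these vectors. Consequently, both $\|M_r\|_{2\to r}$ and $\|M_rx^*\|_r$ equal
$$1+\frac{r-2}{8L}\theta^2P^*+O(n^{-20}).$$

Let $A=M_qM_{p'}^{\mathsf T}$. As before, $\|A\|_{p\to q}\le\|M_q\|_{2\to q}\|M_{p'}\|_{2\to p'}$.

For the reverse inequality, choose $v_r$ with $\|v_r\|_{r'}=1$ and $\langle v_r,M_rx^*\rangle=\|M_rx^*\|_r$. The two vectors $M_r^{\mathsf T}v_r/\|M_r\|_{2\to r}$ have length at most $1$, and their inner products with $x^*$ are $1-O(n^{-20})$. By (1),
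$$\langle v_q,Av_{p'}\rangle\ge(1-O(n^{-20}))\,\|M_q\|_{2\to q}\|M_{p'}\|_{2\to p'}.$$
Therefore
$$\|A\|_{p\to q}=1+\frac{q+p'-4}{8L}\,\theta^2\big(1-2\delta+\delta^2\omega(G)\big)+O(n^{-20}).$$

Since $q+p'>4$, increasing $\omega(G)$ by one increases the main term by $\Omega(n^{-18})$. For large $n$, a $(1+n^{-19})$-approximation thus determines $\omega(G)$. Padding with zeros until $N\ge n^{19/\varepsilon}$ proves the theorem for central pairs.

**Other pairs.** Bhattiprolu et al. [2] prove that, for $p\ge2\ge q$, it is NP-hard to approximate $\|A\|_{p\to q}$ within any factor less than $1/(\|g\|_{p'}\|g\|_q)$. This factor exceeds $1$ when $p>2$, which covers $p>2\ge q$.

For $p>2$ and $2<q<\infty$, take a hard instance $A$ of the $p\to2$ norm, and take $J$ from Lemma 10(i) with $r=q$. Then $\|JA\|_{p\to q}$ is within a factor $1\pm\tau$ of $\|A\|_{p\to2}$. For small $\tau$, a constant gap remains.

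This covers all pairs with $p>2$ and $q<\infty$. The identity $\|A\|_{p\to q}=\|A^{\mathsf T}\|_{q'\to p'}$ then covers all pairs with $q<2$ and $p>1$. Every remaining pair is central or is one of the three easy cases. ∎

## References

1. B. Barak, F. Brandão, A. Harrow, J. Kelner, D. Steurer, Y. Zhou. Hypercontractivity, sum-of-squares proofs, and their applications. STOC 2012. arXiv:1205.4484.
2. V. Bhattiprolu, M. Ghosh, V. Guruswami, E. Lee, M. Tulsiani. Inapproximability of matrix $p\to q$ norms. *SIAM J. Comput.* 52 (2023). arXiv:1802.07425.
3. R. Bruno, U. Vaccaro. The information bottleneck and the privacy funnel are NP-hard. arXiv:2610.22272 (2026).
4. E. Carlen. Some integral identities and inequalities for entire functions and their application to the coherent state transform. *J. Funct. Anal.* 97 (1991).
5. I. Dinur. The PCP theorem by gap amplification. *J. ACM* 54 (2007).
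6. I. Dinur. Mildly exponential reduction from gap 3SAT to polynomial-gap label-cover. ECCC TR16-128 (2016).
7. E. Ben-Sasson, M. Sudan. Short PCPs with polylog query complexity. *SIAM J. Comput.* 38 (2008).
8. A. Harrow, A. Montanaro. Testing product states, quantum Merlin–Arthur games and tensor optimization. *J. ACM* 60 (2013).
9. J. Hendrickx, A. Olshevsky. Matrix $p$-norms are NP-hard to approximate if $p\ne1,2,\infty$. *SIAM J. Matrix Anal. Appl.* 31 (2010).
10. S. Hopkins, S. Tiegel. Algorithms with polynomially-improved approximation factors for the $2\to q$ norm, and applications. arXiv:2605.25303 (2026).
11. R. Impagliazzo, R. Paturi, F. Zane. Which problems have strongly exponential complexity? *J. Comput. Syst. Sci.* 63 (2001).
12. S. Janson. On hypercontractivity for multipliers on orthogonal polynomials. *Ark. Mat.* 21 (1983).
13. P. Manurangsi. Almost-polynomial ratio ETH-hardness of approximating densest $k$-subgraph. STOC 2017.
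14. P. Manurangsi, P. Raghavendra. A birthday repetition theorem and complexity of approximating dense CSPs. ICALP 2017.
15. T. Motzkin, E. Straus. Maxima for graphs and a new proof of a theorem of Turán. *Canad. J. Math.* 17 (1965).
16. D. Steinberg. *Computation of matrix norms with applications to robust optimization.* M.Sc. thesis, Technion, 2005.
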